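# The irreducible components of the variety of simple Lie algebras in characteristic p > 3

Claude

*Autonomous unpublished manuscript*

**Abstract.** The simple Lie algebras over an algebraically closed field of characteristic $p>3$ are known up to isomorphism, the finest part of the list being Skryabin's normal shapes of symplectic and contact forms. In this paper we find how these algebras fit together in the variety of Lie brackets. We determine the irreducible components of the simple locus, their intersections and their generic members. In particular, all rigid simple Lie algebras are listed.

**Contents**

- Preface
- 1\. Simple Lie algebras, their derivations, semicontinuous invariants
- 2\. Frames and irreducible families
- 3\. Deformations which change the type or the number of indeterminates
- 4\. Preparation to the separation of the classes
- 5\. The irreducible components
- 6\. Normal shapes of the generic algebras

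## Preface

Let $\mathbb F$ be an algebraically closed field of characteristic $p>3$. The Lie brackets on $\mathbb F^d$ form an affine variety, and the simple ones form an open subset $\mathcal L_d$. The $GL_d$-orbits are the isomorphism classes. An algebra is *rigid* if its orbit is open, and $L$ is a *degeneration* of $L'$ if it lies in the closure of the orbit of $L'$.

The classification theorem of Block, Wilson, Strade and Premet [St, PS], completed by the normal shapes of Tyurin, Wilson and Skryabin [Ty, W2, Sk1], gives the set of orbits in $\mathcal L_d$. It does not say which algebras can be deformed into which. We solve this problem at the level of irreducible components, for all $d$.

The components do not follow the division into Cartan types.

- A nonrestricted Witt algebra in $m$ indeterminates deforms into a special algebra in $m+1$ indeterminates.
- A nonrestricted contact algebra deforms into a Hamiltonian algebra.
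- The Hamiltonian algebras of the first type of a given dimension lie in one component, whatever their number of indeterminates.

Once these deformations are taken into account, the nonclassical algebras fall into six series of *classes*, defined in §1. Each class is closed and irreducible. The only other relations are the degenerations of $\mathfrak{psl}(p^k)$ to a Hamiltonian algebra and, for $p=5$, of $E_8$ to a special algebra (Theorem 5.1). Outside two Hamiltonian series every component has a dense orbit, which we write down (Theorems 6.1 and 6.2).

Rudakov [Ru] proved that the classical algebras are rigid. Kac [Ka] found continuous families of Hamiltonian algebras. Dzhumadil'daev and Kostrikin [DK] studied the deformations of $W(1;n)$, and Viviani [Vi] studied $H^2(L,L)$ for the restricted algebras of Cartan type. Cohomology alone does not decide rigidity, since a nontrivial cocycle may integrate to a family of isomorphic algebras; see [BLLS]. The degeneration of $\mathfrak{psl}(p^k)$ is well known, and that of $E_8$ is due to Premet [Pr]. The frames of §2 are those of Kaplansky's generalized Witt algebras [Re, W1]. For $k=1$, Proposition 3.2 is the familiar passage from the Zassenhaus to the Albert–Zassenhaus algebras, and Proposition 3.3 uses a standard device of Poisson geometry.

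Our results concern the Zariski topology. We determine neither the scheme structure of $\mathcal L_d$ nor all degenerations inside a single component.

## 1. Simple Lie algebras, their derivations, semicontinuous invariants

Let $O=O(n)$ be the divided power algebra in $x_1,\dots,x_m$ with heights $n=(n_1,\dots,n_m)$, and put $N=\sum n_i$. Let $\mathfrak m$ be its maximal ideal, $W=W(n)$ its algebra of special derivations, and $\Omega$ its complex of forms. Write $\bar x_i=x_i^{(p^{n_i}-1)}$. The $p$-closure of $W$ in $\operatorname{Der}O$ is
$$W_p=W\oplus\langle\partial_i^{p^l}\mid 0<l<n_i\rangle .$$

A derivation $x$ has a *value* $x(0)$ in $V=(\mathfrak m/\mathfrak m^2)^*$. The values of the $\partial_i^{p^l}$, $0\le l<n_i$, form a basis of $V$. Let $V_0$ be the span of those with $l=0$. An element of $W_p$ lies in $W$ exactly when its value lies in $V_0$. Let $\varphi$ be the $p$-semilinear operator on $V$ with $\partial_i^{p^l}\mapsto\partial_i^{p^{l+1}}$. Jacobson's formula gives
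$$x^p(0)\equiv\varphi(x(0))\pmod{V_0}\qquad(x\in W_p).\tag{1.1}$$
A simple algebra $L\subseteq W$ of Cartan type takes all values in $V_0$. Hence its $p$-closure takes all values in $V$ and maps onto $W_p/W$.

Volume and symplectic forms lie in complexes $u\Omega$, where $\theta=u^{-1}du$ is an arbitrary closed element of $\Omega^1$ [Sk1, §1]. We identify $u\Omega$ with $\Omega$ equipped with $d_\theta=d+\theta\wedge$. A form is of the *first type* if $\theta$ is *logarithmic*, that is, $\theta=f^{-1}df$ for a unit $f\in O$. We then take $\theta=0$. Otherwise it is of the *second type*, and $d_\theta$ is acyclic.

For a symplectic form $\omega$ define $X_f$ by $i_{X_f}\omega=-d_\theta f$. Then
$$[X_f,X_g]=X_{[f,g]},\qquad [f,g]=X_f(g)+\theta(X_f)g=\omega(X_f,X_g).\tag{1.2}$$
In the second type, $f\mapsto X_f$ is a bijection of $O$ onto the annihilator of $\omega$ in $W$. For a contact form $\alpha$, let $X_f$ be the contact field with $\alpha(X_f)=f$. In all these cases the simple algebra is $[X_O,X_O]$.

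By the classification theorem, every nonclassical simple Lie algebra belongs to one of the following *families* [St, PS]. Each family includes all heights with sum $N\ge m$. We put $\delta_k=1$ if $p\mid k+1$ and $\delta_k=0$ otherwise. The Pfaffian is that of the class $[\omega]\in H^2(\Omega)=\bigwedge^2H^1(\Omega)$.

| Family | Algebras | Dimension |
|---|---|---|
| $W(m,N)$ | Witt | $mp^N$ |
| $S(m,N)$, $m\ge3$ | special, first type | $(m-1)(p^N-1)$ |
| $S^*(m,N)$, $m\ge3$ | special, second type | $(m-1)p^N$ |
| $H'(2k,N)$ | Hamiltonian, first type, $\operatorname{Pf}[\omega]\ne0$ | $p^N-1$ |
| $H''(2k,N)$ | Hamiltonian, first type, $\operatorname{Pf}[\omega]=0$ | $p^N-2$ |
| $H^*(2k,N)$ | Hamiltonian, second type | $p^N-\delta_k$ |
| $K(2k-1,N)$ | contact, with $K(1,N)=W(1,N)$ | $p^N-\delta_k$ |
| $M(N)$, $p=5$ | Melikian $M(n_1,n_2)$, $n_1+n_2=N$ | $5^{N+1}$ |

We regard a family as a subset of $\mathcal L_d$, empty if $m>N$. The *classes* are
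$$\begin{aligned}
\mathcal W(m,N)&=W(m,N)\cup S^*(m+1,N)&&(2\le m\le N),\\
\mathcal K(k,N)&=K(2k-1,N)\cup H^*(2k,N)&&(1\le 2k-1\le N),\\
\mathcal S(m,N)&=S(m,N)&&(3\le m\le N),\\
\mathcal H'(N)&=\textstyle\bigcup_kH'(2k,N)&&(N\ge2),\\
\mathcal H''(N)&=\textstyle\bigcup_kH''(2k,N)&&(N\ge2),\\
\mathcal M(N)&=M(N)&&(N\ge2,\ p=5).
\end{aligned}$$

We use the following known results.

**(A)** [Ty, W2] Up to conjugation and a scalar, a volume form is $dx$, $(1-\bar x_1\cdots\bar x_m)dx$ or $\exp(x_l)dx$, where $dx=dx_1\wedge\dots\wedge dx_m$. In the second type the conjugacy class depends only on $\theta$ modulo logarithmic forms.

**(B)** [Sk1, Theorems 5.1, 5.2] A symplectic form of the second type is conjugate to $d(\exp(x_1)\sum y_i\,dx_i)$. A contact form is conjugate to a unit multiple of $dz+\sum y_i\,dx_i$. Here the indeterminates have been suitably renamed.

**(C)** [Sk2, Ku2] For $L$ of Cartan type, $\operatorname{Der}L$ is the algebra of all elements of $W_p$ which multiply the form by a scalar (by a function, in the contact case). Isomorphic algebras have the same heights and conjugate forms, up to such a factor.

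**(D)** [PS, §3; Sk2] In an algebra of Cartan type the least codimension of a proper subalgebra is $m$.

**(E)** [Fa] Among $W(n)$ and the graded special and contact algebras, a nonzero invariant symmetric form exists only on the special algebras with $m=3$ and the contact algebras with $p\mid m+5$.

**(F)** [Ku3; St, Vol. I] The algebra $\operatorname{Der}M(n_1,n_2)$ is spanned by $M(n_1,n_2)$ and the $\partial_i^{p^l}$, $0<l<n_i$. A filtered algebra whose graded algebra is $M(n_1,n_2)$, with the natural grading, is isomorphic to $M(n_1,n_2)$. Proper subalgebras of $M(1,1)$ have codimension at least $5$.

**(G)** [Ru, PS] The classical simple algebras are rigid and restricted, and they have nondegenerate invariant forms. The other restricted simple algebras are the graded algebras of Cartan type with all heights $1$, and $M(1,1)$.

**(H)** [W1, Ku1] Let $A$ be a truncated polynomial algebra of dimension $p^N$. Let $W'\subseteq\operatorname{Der}A$ be a Lie subalgebra which is a free $A$-submodule of rank $m$ and preserves no nontrivial ideal. Then $(A,W')\cong(O(n),W(n))$ for some heights with sum $N$.

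For a simple algebra $L$, let $L_p$ be the $p$-closure of $\operatorname{ad}L$. Define:

- $\ell(L)=\dim L_p/L$ and $o(L)=\dim\operatorname{Der}L/L$, so that $\ell\le o$;
- $\tau(L)$, the largest dimension of a torus in $L_p$;
- $\mu(L)$, the least codimension of a proper subalgebra;
- $\rho(L)$, the least dimension of the Fitting null component of $\operatorname{ad}x$, for $x\in L$.

**Lemma 1.1.** *Each of the conditions $\ell\le c$, $\tau\le c$, $\mu\le c$, $o\ge c$, $\rho\ge c$ defines a closed subset of $\mathcal L_d$. So does the existence of a nonzero invariant symmetric form.*

**Proof.** The space $L_p$ is spanned by the operators $(\operatorname{ad}y)^{p^j}$. Independent operators of this kind stay independent for nearby brackets, which settles $\ell$.

A torus is generated by one element $x$, a sum of such operators. The same sum makes sense for nearby brackets. Its semisimple part generates the span of the $x^{p^{d+i}}$, $i\ge0$, and the dimension of this span cannot drop nearby. This settles $\tau$.

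For $\mu$ use the completeness of Grassmannians. The remaining conditions are rank conditions on matrices which depend regularly on the bracket. ∎

## 2. Frames and irreducible families

Let $\Gamma=(\mathbb Z/p)^N$, and let $A=\mathbb F[\Gamma]$ have the basis $e_\gamma$. The torus $T=\operatorname{Hom}(\Gamma,\mathbb F)$ acts on $A$ by $te_\gamma=\gamma(t)e_\gamma$. A *frame* is a linearly independent tuple $D_1,\dots,D_m\in T$ on which no nonzero $\gamma\in\Gamma$ vanishes. The frames form a nonempty open subset of $T^m$.

By (H), the pair $(A,\sum AD_i)$ is isomorphic to some $(O(n),W(n))$. Every $n$ occurs: for $m=1$ this is clear, and in general one takes tensor products. We identify $V$ with $T$ and $V_0$ with the span of the frame. Then
$$\Omega=A\otimes\textstyle\bigwedge V_0^*,\qquad d(e_\gamma\xi)=e_\gamma\,\gamma\wedge\xi .$$
Elements of $\bigwedge V_0^*$ will be called *constant*. Every closed form is the sum of a unique constant form and an exact one.

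**Lemma 2.1.** *Every closed $1$-form $\theta$ is the sum of a constant form and a logarithmic one.*

**Proof.** The operators $D_i+\theta(D_i)$ on $A$ commute, so they have a common eigenvector $f$. The ideal $fA$ is stable under the frame, hence $f$ is a unit. The form $\theta+f^{-1}df$ is constant. ∎

A constant form is logarithmic exactly when it comes from $\Gamma$. Call the heights *balanced* if any two of them differ by at most $1$.

**Lemma 2.2.** *The frames with balanced heights form a dense open set.*

**Proof.** By (1.1), the span of the $D_i^{p^l}$ with $l<j$ has dimension $\sum_i\min(n_i,j)$. This is at most $\min(mj,N)$. Equality holds for all $j$ exactly when the heights are balanced. ∎

**Proposition 2.3.** *Each nonempty family is irreducible, and its members with balanced heights are dense in it.*

**Proof.** Parametrize the family by a frame together with the following data. Here $\theta$ runs over the constant forms which do not come from $\Gamma$, and $\alpha\in\Omega^1$.

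- For $W$ and $M$: nothing.
- For $S$: a generator of $\Omega^m$.
- For $S^*$: a generator of $\Omega^m$ and $\theta$.
- For $K$: a contact form $\alpha$.
- For $H^*$: $\theta$ and $\alpha$ such that $d_\theta\alpha$ is nondegenerate.
- For $H'$ and $H''$: a constant $2$-form $\omega_0$ and $\alpha$ such that $\omega_0+d\alpha$ is nondegenerate, with $\operatorname{Pf}\omega_0\ne0$ or $\operatorname{Pf}\omega_0=0$ respectively.

The Pfaffian is irreducible, so each parameter variety is irreducible. By Lemma 2.1 we obtain all members of the family.

In the Cartan types the simple algebra is a subspace of $\operatorname{Der}A$ of constant dimension. It is the kernel or the image of a linear map depending regularly on the parameter. (For $S$ it consists of the $\delta$ with $i_\delta\omega$ exact.) These subspaces form a vector bundle. The variety of their bases is irreducible and maps onto the family.

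The multiplication in a Melikian algebra involves only the product in $O$ and two commuting derivations [St, Vol. I, §4.3]. Substitute $A,D_1,D_2$ for them. Taylor expansion along the frame embeds the result in the completed Melikian algebra. For the induced filtration its graded algebra is $M(n_1,n_2)$, where $(n_1,n_2)$ are the heights of the frame. By (F) it is isomorphic to $M(n_1,n_2)$. Thus the frames parametrize $M(N)$.

The density assertion follows from Lemma 2.2. ∎

## 3. Deformations which change the type or the number of indeterminates

Suppose that $N>m$. Choose $j$ with $n_j\ge2$ and put
$$D=\partial_j^p,\qquad W'=W\oplus OD .$$
By (H), $(O,W')$ is a divided power algebra in $m+1$ indeterminates with its special derivations. Let $dx_1,\dots,dx_m,\eta$ be dual to the commuting basis $\partial_1,\dots,\partial_m,D$ of $W'$. For $t\in\mathbb F^\times$ the form $\theta_t=t^{-1}\eta$ is closed. It is not logarithmic, because the nilpotent operator $D$ does not have the eigenvalue $t^{-1}$.

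**Proposition 3.1.** *If $2\le m<N$, then $W(m,N)$ lies in the closure of $S^*(m+1,N)$.*

**Proof.** Consider the volume form $dx\wedge\eta$ in the complex twisted by $\theta_t$. A field $\delta+aD$ with $\delta\in W$ annihilates it exactly when $\operatorname{div}\delta+Da+t^{-1}a=0$. So the special algebra of this form consists of the fields
$$\delta-t\bigl((1+tD)^{-1}\operatorname{div}\delta\bigr)D,\qquad\delta\in W .$$
They depend polynomially on $t$, and at $t=0$ they form $W$. ∎

**Proposition 3.2.** *If $N\ge2k$, then $K(2k-1,N)$ lies in the closure of $H^*(2k,N)$.*

**Proof.** Take the contact form $\alpha$ in the shape (B), and extend it by $\alpha(D)=0$. Its coefficients are linear, so $i_Dd\alpha=0$. The form
$$\omega_t=d_{\theta_t}\alpha=d\alpha+t^{-1}\eta\wedge\alpha$$
is nondegenerate on $W'$, hence symplectic of the second type.

Let $X_f$ be the contact fields of $\alpha$, and put $E=X_1$. We have $i_{X_f}d\alpha=-df+E(f)\alpha$ on $W$. It follows that
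$$X_f^t=X_f+t\bigl(D(f)E-E(f)D\bigr)$$
satisfies $i_{X_f^t}\omega_t=-d_{\theta_t}f$ on $W'$. So the $X_f^t$ are the Hamiltonian fields of $\omega_t$ for $t\ne0$, and the contact fields of $\alpha$ for $t=0$. The derived algebras have dimension $p^N-\delta_k$ for all $t$. They form the required family. ∎

**Proposition 3.3.** *If $N\ge2k+2$, then $H'(2k,N)$ lies in the closure of $H'(2k+2,N)$, and $H''(2k,N)$ lies in the closure of $H''(2k+2,N)$.*

**Proof.** Let $\omega$ be of the first type, with Poisson bracket $\{\,,\}$ and simple algebra $L$. Let $\int f$ be the class of $f\omega^k$ in the one-dimensional space $H^{2k}(\Omega)$. This functional kills $\{O,O\}$, and $\int1=0$ exactly when $\operatorname{Pf}[\omega]=0$. The table of dimensions therefore gives
$$L=(\ker\textstyle\int+\mathbb F)/\mathbb F .$$

There is $v\in V$ such that $v$ and $\varphi(v)$ are independent modulo $V_0$. If some $n_i\ge3$, take $v=\partial_i^p$. Otherwise there are two heights $n_i=n_j=2$, and we take $v=\partial_i^p+\partial_j$.

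Choose $D$ with value $v$ in the $p$-closure of $L$, and put $D'=D^p$. These derivations commute, normalize $W$, preserve the bracket, and are annihilated by $\int$. Consequently
$$\{f,g\}_t=\{f,g\}+t\bigl(D(f)D'(g)-D'(f)D(g)\bigr)$$
is a Poisson bracket, and $\int\{f,g\}_t=0$.

By (1.1) the sum $W''=W\oplus OD\oplus OD'$ is direct, and (H) applies to it. For $t\ne0$ the new bracket is a nondegenerate element of $\bigwedge^2W''$. So it comes from a symplectic form of the first type in $2k+2$ indeterminates.

The simple algebra of this form is $(\{O,O\}_t+\mathbb F)/\mathbb F$. It is contained in the fixed space $(\ker\int+\mathbb F)/\mathbb F$. It equals that space at $t=0$, hence for all but finitely many $t$. The dimension shows that the new algebra is of type $H'$ or $H''$ according as $L$ is. ∎

**Corollary 3.4.** *Every class is irreducible. Its nonempty family with the largest number of indeterminates is dense in it.*

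We write $H(2k;\mathbf 1)$ and $S(3;\mathbf 1)$ for the restricted simple algebras of dimensions $p^{2k}-2$ and $2(p^3-1)$.

**Proposition 3.5.** *The algebra $H(2k;\mathbf 1)$ is a degeneration of $\mathfrak{psl}(p^k)$. If $p=5$, then $S(3;\mathbf 1)$ is a degeneration of $E_8$.*

**Proof.** Consider the associative algebra with generators $x_i,y_i$, $1\le i\le k$. The relations are $x_i^p=y_i^p=0$ and $y_ix_i-x_iy_i=t$, all other pairs of generators commuting. Use its basis of ordered monomials.

For $t\ne0$ this is the matrix algebra of size $p^k$, and the trace vanishes on every basis monomial except the top one. The commutator divided by $t$ is polynomial in $t$, and at $t=0$ it is the Poisson bracket. Restrict it to the span of the other monomials and factor out $1$. This gives the first assertion.

For $p=5$, Premet [Pr, §4] constructed a filtration of $E_8$ whose graded algebra is $S(3;\mathbf 1)$. The graded algebra of a filtration is a degeneration. ∎

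## 4. Preparation to the separation of the classes

**Lemma 4.1.** *Equal dimensions occur in two distinct classes only in the following cases.*

1. *The dimension is $p^N-1$, and the classes are among $\mathcal H'(N)$ and the $\mathcal K(k,N)$ with $p\mid k+1$.*
2. *The dimension is divisible by $p$, and the classes are among the $\mathcal W$, the $\mathcal M$, and the $\mathcal K(k,N)$ with $p\nmid k+1$.*

**Proof.** Outside the series $\mathcal S$ this is seen from the residue of the dimension modulo $p$. So let $d=(m-1)(p^N-1)$ with $3\le m\le N$.

Suppose $d=ap^{N'}$ with $a\le N'$. Then $p^{N'}\le m-1<N$, whence $d<N^2$. This is false.

Suppose $d=p^{N'}-2$. Then $p^N-1$ divides $p^r-2$ for some $0\le r<N$. This is also false.

Suppose $d=c(p^{N'}-1)$ with $c<N'$ and $N'\ne N$. Put $g=\gcd(N,N')$ and $P=\max(N,N')$. The integer $(p^P-1)/(p^g-1)$ exceeds $p^{P/2}>P$. But it must divide $c$ or $m-1$, both smaller than $P$. Hence $N'=N$ and $c=m-1$, and the class is $\mathcal S(m,N)$ itself. ∎

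**Lemma 4.2.** *The invariants $\ell$ and $o$ satisfy the following relations.*

| Class | Relation |
|---|---|
| $\mathcal W(m,N)$ | $\ell=o=N-m$ |
| $\mathcal K(k,N)$, $p\nmid k+1$ | $\ell=o=N-2k+1$ |
| $\mathcal K(k,N)$, $p\mid k+1$ | $N-2k\le\ell\le o=N-2k+2$ |
| $\mathcal M(N)$ | $\ell=o=N-2$ |
| $\mathcal H'(N)$ | $\ell\ge N$ |

**Proof.** The Melikian case is contained in (F). In the Cartan types, (C) identifies $L_p\subseteq\operatorname{Der}L$ with subalgebras of $W_p$. Both map onto $W_p/W$, whose dimension is $N$ minus the number of indeterminates. This settles the Witt and contact algebras.

For a form of the second type, $W\cap\operatorname{Der}L$ is the annihilator of the form extended by one field $\mathbf E$ which multiplies the form by $1$. This gives the values of $o$.

For $\exp(x_1)dx$ take $\mathbf E=x_2\partial_2$. For the symplectic form in (B) take $\mathbf E=\sum y_i\partial_{y_i}$. In both cases $\partial_{x_1}-\mathbf E$ annihilates the form, and its $p^{n_1}$-th power is $-\mathbf E$. So $\mathbf E\in L_p$ whenever $L$ is the whole annihilator. This gives the values of $\ell$.

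It remains to treat $\mathcal H'(N)$. Use a frame, so that $\omega=\omega_0+d\alpha$ with $\omega_0$ nondegenerate on $V_0$. Let $\Omega_A=A\otimes\bigwedge T^*$ be the ordinary de Rham complex of $A$, and let $\operatorname{res}:\Omega_A\to\Omega$ be restriction. Lift $\omega_0$ to a constant form $\tilde\omega_0$, lift $\alpha$ to $\tilde\alpha$, and put $\tilde\omega=\tilde\omega_0+d\tilde\alpha$.

For $x\in L_p$ the form $\operatorname{res}(i_x\tilde\omega)$ is closed, since $x$ annihilates $\omega$. Define
$$\kappa(x)=\bigl(x(0)+V_0,\ [\operatorname{res}(i_x\tilde\omega)]\bigr)\in T/V_0\oplus V_0^* .$$
This linear map vanishes on $L$.

By [BK, Lemma 2.1], the form $i_{x^p}\tilde\omega-L_x^{p-1}i_x\tilde\omega$ is closed, with Cartier image $i_xC\tilde\omega$. Its class is therefore $i_t\tilde\omega_0$, where $t=x(0)^p\in T$. The restriction of $L_x^{p-1}i_x\tilde\omega$ is exact, because $W_p$ acts trivially on $H^1(\Omega)$. Hence
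$$\kappa(x^p)=\bigl(t+V_0,\ (i_t\tilde\omega_0)|_{V_0}\bigr).$$
The right-hand side is injective in $t$, as $\omega_0$ is nondegenerate. Moreover $t$ runs over all of $T$. Thus $\ell\ge N$. ∎

**Lemma 4.3.** *We have $\tau\ge N$ on $\mathcal W(m,N)$, and $\tau\le N-k+1$ on $\mathcal K(k,N)$.*

**Proof.** By (A) and Lemma 2.1, an algebra $L\in\mathcal W(m,N)$ has a $\Gamma$-graded realization: use a frame and, in the special case, a constant $\theta$ and a constant volume form. Then $T\subseteq\operatorname{Der}L=L_p$, which proves the first assertion.

The class $\mathcal K(k,2k-1)$ consists of the restricted contact algebra, whose toral rank is $k$ [St, Vol. I, §7.5]. For $N\ge2k$, Lemma 1.1 and Corollary 3.4 reduce the second assertion to $L\in H^*(2k,N)$.

Let $\mathfrak t\subseteq L_p$ be a torus. The subspace $\mathfrak t_1=\mathfrak t\cap X_O$ has codimension at most $N-2k+1$ in $\mathfrak t$. By (1.2), the values of $\mathfrak t_1$ form an isotropic subspace of $V_0$.

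Let $\mathfrak t_0\subseteq\mathfrak t_1$ consist of the elements with zero value, and let $r=\dim\mathfrak t_0$. These elements are semisimple and map $V$ into $V_0$. So $\mathfrak t_0$ acts faithfully on $V_0$, by commuting semisimple elements of $\mathfrak{sp}(V_0)$. Its common kernel is nondegenerate, has dimension at most $2(k-r)$, and contains the values of $\mathfrak t_1$. Thus $\dim\mathfrak t_1\le r+(k-r)=k$. ∎

**Lemma 4.4.** *If $L\in H^*(2k,N)$ and $p\nmid(k+1)(k+2)$, then $L$ has no nonzero invariant symmetric form.*

**Proof.** Here $L=X_O$. Take $\omega$ as in (B), and let $\mathbf E=\sum y_i\partial_{y_i}\in L_p$. Suppose that $\beta$ is a nonzero invariant form. It is nondegenerate and $L_p$-invariant.

Define $e\in L$ by $\beta(e,X_f)=f(0)$. Since $[\mathbf E,X_f]=X_{\mathbf E f-f}$, the element $e$ has $\mathbf E$-weight $1$.

For $f\in\mathfrak m^2$ the field $X_f$ has zero value. By (1.2), $[f,g](0)=0$ for all $g$, and so $[e,X_f]=0$. This means that $e(f)+\theta(e)f=0$ for all $f\in\mathfrak m^2$. Replacing $f$ by $fg$, we obtain $f\,e(g)=0$. Hence $e\in\operatorname{Ann}(\mathfrak m^2)\,W$.

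This last space has a filtration with two factors, $\Sigma\otimes V_0$ and $\Sigma\otimes V\otimes V_0$, where $\Sigma$ is the socle of $O$. The algebra $X_{\mathfrak m^2}$ acts on $V_0$ as $\mathfrak{sp}(V_0)$, and it acts trivially on $\Sigma$ and $V/V_0$. Its only invariants in the two factors form the line $\Sigma\otimes\omega(0)^{-1}$.

The $\mathbf E$-weights of $\Sigma$ and $\omega(0)^{-1}$ are $-k$ and $-1$. So $e$ has weight $-k-1$. This forces $p\mid k+2$, a contradiction. ∎

**Lemma 4.5.** *Every Melikian algebra has a nonzero invariant symmetric form and satisfies $\mu\ge5$.*

**Proof.** Both facts are essentially known. Write $M=W\oplus O\oplus\widetilde W$, with the multiplication of [St, Vol. I, §4.3], and let $\int$ be the coefficient of $\bar x_1\bar x_2$. Put
$$\beta(f,g)=\textstyle\int fg,\qquad \beta(D,\widetilde E)=\beta(\widetilde E,D)=\int\det(D,E),$$
and let all other pairings be zero. Integration by parts shows that $\beta$ is invariant.

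Let $P\subseteq M$ be a subalgebra of codimension at most $4$. By (F) it contains $M(1,1)$. This simple algebra of dimension $125$ must act trivially on $M/P$. So $P$ contains all root spaces of the standard torus with nonzero weight. They generate an ideal, and hence $P=M$. ∎

## 5. The irreducible components

**Theorem 5.1** ($p>3$).

1. *Every class is closed and irreducible in $\mathcal L_d$.*
2. *The orbit of a classical simple algebra is closed in $\mathcal L_d$, with two exceptions. The closure of the orbit of $\mathfrak{psl}(p^k)$ contains one more orbit, that of $H(2k;\mathbf 1)$. For $p=5$, the closure of the orbit of $E_8$ contains one more orbit, that of $S(3;\mathbf 1)$.*
3. *The irreducible components of the varieties $\mathcal L_d$ are the closures of the classical orbits and the classes other than $\mathcal H''(2)$. Two components meet only along the exceptional orbits in (2).*

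**Proof.** (1) Irreducibility is Corollary 3.4. The classical orbits are open, so they do not meet the closure of any class.

Suppose that an algebra $L$ of a class $\mathcal C$ lies in the closure of a class $\mathcal C'\ne\mathcal C$. By Lemma 1.1,
$$\ell(L)\le\max_{\mathcal C'}\ell\le\max_{\mathcal C'}o,\qquad o(L)\ge\min_{\mathcal C'}o\ge\min_{\mathcal C'}\ell .$$
So the intervals $[\min\ell,\max o]$ of the two classes meet. We go through the cases of Lemma 4.1, using Lemma 4.2.

In dimension $p^N-1$ the intervals are contained in $[N,\infty)$ and in the sets $[N-2k,N-2k+2]$ with $k\equiv-1\pmod p$. These are pairwise disjoint, so this case does not occur.

Let the dimension be divisible by $p$. Each interval is then a point, and the two points coincide. This excludes two classes of the series $\mathcal K$. It also excludes two classes of the series $\mathcal W$: if $mp^N=m'p^{N'}$ and $N<N'$, then $m>m'$ and $N-m<N'-m'$. Finally, it excludes the pair $\mathcal M(N)$, $\mathcal W(5^j,N+1-j)$, since $j+5^j\ne3$. Two pairs remain.

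*The pair $\mathcal W(p^j,N)$, $\mathcal K(k,N+j)$, where $j\ge1$ and $2k=p^j+j+1$.* Here $j$ is even, so $j\ge2$.

- Suppose $L$ is in the first class. Lemmas 1.1 and 4.3 give $N\le N+j-k+1$. Then $p^j\le j+1$, which is false.
- Suppose $L$ is in the second class. By (D), $\mu(L)\ge2k-1=p^j+j$. But $\mu\le p^j+1$ on the first class, contrary to Lemma 1.1.

*The pair $\mathcal M(N)$, $\mathcal K(2,N+1)$, where $p=5$.*

- Suppose $L$ is in the first class. Then $\mu(L)\ge5$ by Lemma 4.5, whereas $\mu\le4$ on the second class.
- Suppose $L$ is in the second class. Then it has a nonzero invariant form, by Lemmas 1.1 and 4.5. This contradicts (E) if $L$ is a contact algebra, and Lemma 4.4 if $L$ is Hamiltonian.

This proves (1).

(2) The two degenerations exist by Proposition 3.5. Conversely, let $L$ be a degeneration of a classical algebra $L'$ with $L\not\cong L'$. By (G) and Lemma 1.1, $L$ is nonclassical and restricted, and it has a nonzero invariant form. By (E) and (G) there are only three possibilities:

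- $L=H(2k;\mathbf 1)$;
- $L=S(3;\mathbf 1)$;
- $L$ is $M(1,1)$ or a contact algebra with $p\mid m+5$, and its dimension is a power of $p$.

The dimension of $L'$ is $r^2-1$, or $r^2-2$ with $p\mid r$, or $r(r-1)/2$, or one of $14,52,78,133,248$. None of these is a power of $p$. This excludes the third possibility.

Let $d=p^{2k}-2$. This number is congruent to $2$ modulo $3$, so it is not of the form $r(r-1)/2$. It is neither $r^2-1$ nor an exceptional dimension. Hence $L'=\mathfrak{psl}(p^k)$.

Let $L=S(3;\mathbf 1)$. The centralizer of its standard torus consists of the fields
$$(x_1x_2x_3)^j\sum c_ix_i\partial_i,\qquad\sum c_i=0,\quad0\le j\le p-2 .$$
So $\rho(L')\le\rho(L)\le2(p-1)$. An algebra of type $A$, $B$, $C$ or $D$ has dimension at most $2\rho^2+\rho+2$. For $\rho\le2(p-1)$ this is less than $2(p^3-1)$. Thus $L'$ is exceptional, which forces $d=248$, $p=5$ and $L'=E_8$.

(3) The closed irreducible sets in (1) and (2) cover $\mathcal L_d$. They are finite in number, and they meet only as described. The class $\mathcal H''(2)$ is the single orbit of $H(2;\mathbf 1)$. The classes $\mathcal H''(2k)$ with $k\ge2$, and the class $\mathcal S(3,3)$, contain nonrestricted algebras. So they do not lie in the closure of a classical orbit. ∎

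## 6. Normal shapes of the generic algebras

In the first four rows of the next table the heights are balanced and nondecreasing. We let $s$ be the number of indeterminates of the least height. In the last two rows $y_1$ has height $2$, all other heights are $1$, and $y_{k+1}=y_1$.

**Theorem 6.1.** *Each of the following components contains a dense orbit.*

| Component | Algebra, or its form |
|---|---|
| $\mathcal W(m,N)$, $N>m$ | $\exp(x_1)\,dx_1\wedge\dots\wedge dx_{m+1}$ |
| $\mathcal K(k,N)$, $N\ge2k$ | $d\bigl(\exp(x_s)(x_1dx_2+x_3dx_4+\dots+x_{2k-1}dx_{2k})\bigr)$ |
| $\mathcal S(m,N)$ | $(1-\bar x_1\cdots\bar x_m)\,dx_1\wedge\dots\wedge dx_m$ |
| $\mathcal M(N)$ | $M(n_1,n_2)$ |
| $\mathcal W(m,m)$, $\mathcal K(k,2k-1)$ | the restricted Witt or contact algebra |
| $\mathcal H'(2k+1)$ | $\sum_{i=1}^k dx_i\wedge dy_i+\sum_{i=1}^{k}\bar x_i\bar y_{i+1}\,dx_i\wedge dy_{i+1}$ |
| $\mathcal H''(2k+1)$ | $\sum_{i=1}^k dx_i\wedge dy_i+\sum_{i=1}^{k-1}\bar x_i\bar y_{i+1}\,dx_i\wedge dy_{i+1}$ |

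**Proof.** By Corollary 3.4 and Proposition 2.3, we may take the largest number of indeterminates and fix balanced heights. This settles $\mathcal M(N)$ and the restricted algebras. For $\mathcal S(m,N)$, a generic volume form is not exact, and (A) applies.

In the second type we may take $u=\exp(x)$, with $x\ne0$ in the span of the indeterminates [Sk1, Corollary 1.16]. A generic $x$ has the least height. By (A) this settles $\mathcal W(m,N)$.

For a symplectic form of the second type, let $V_{\min}$ be the span of the $\partial_i$ of the least height. There are at most two distinct heights. So the invariants in [Sk1, Theorem 5.1] reduce to the height of $x$, the rank of $\omega(0)$ on $V_{\min}$, and whether $x$ vanishes on the radical of this restriction. Generically the rank is maximal, and $x$ is nonzero on the radical when the radical is nonzero. The form in the table has these invariants.

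Finally, let $N=2k+1$. The heights are $(1,\dots,1,2)$, and
$$\omega=\sum_{i<j}(a_{ij}+b_{ij}\bar x_i\bar x_j)\,dx_i\wedge dx_j$$
by [Sk1, Corollary 2.8]. Restrict $a$ and $b$ to the $2k-1$ indeterminates of height $1$. Up to a Frobenius twist of the entries of $b$, the resulting pencil of alternating forms is an invariant of $\omega$ [Sk1, Proposition 7.1].

For generic $\omega$ this pencil is generic. This holds in $\mathcal H''$ too, because every alternating form on a hyperplane extends to a degenerate one. The forms of corank at least $3$ have codimension $3$. Hence every nonzero member of the pencil has corank $1$.

It follows that the pencil has no orthogonal summand of positive even dimension. Indeed, the Pfaffian of such a summand vanishes on some member, which then has corank at least $3$. In particular, $\omega$ is indecomposable.

By [Sk1, Theorem 7.3], an indecomposable form with these heights is given by a cycle or a path. Its vertices are the indeterminates, and its edges come alternately from $a$ and $b$. The cycle has nondegenerate $b$. It carries no parameter, since the two sums of heights in that theorem differ. This is the form listed for $\mathcal H'$.

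The path has degenerate $b$. Its vertex of height $2$ must be an end, since deleting an interior vertex leaves a piece with a positive even number of vertices. The two ends give equivalent forms. This is the form listed for $\mathcal H''$. ∎

**Theorem 6.2.** *A dense subset of $\mathcal H'(2k)$, respectively $\mathcal H''(2k)$, consists of the algebras of the forms*
$$\omega_\lambda=\sum_{i=1}^k(1+\lambda_i\bar x_i\bar y_i)\,dx_i\wedge dy_i ,$$
*where all heights are $1$ and no $\lambda_i$, respectively exactly one $\lambda_i$, is zero. Two such algebras are isomorphic if and only if the multisets $\{\lambda_i\}$ are proportional. Thus the generic algebra depends on exactly $k-1$ parameters in $\mathcal H'(2k)$, and on exactly $k-2$ parameters in $\mathcal H''(2k)$, $k\ge2$.*

**Proof.** By Corollary 3.4 we may take all heights equal to $1$. Generically the Pfaffian of the pencil of $a$ and $b$ has simple roots. Then $\omega$ splits into summands in two indeterminates, which gives the shape $\omega_\lambda$. The multiset $\{\lambda_i\}$ is a complete invariant of conjugacy [Sk1, Theorems 7.2, 7.3].

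Multiplying $\omega_\lambda$ by $c$ and rescaling the $x_i$ replaces $\lambda$ by $c^{1-p}\lambda$. The assertion now follows from (C). ∎

**Corollary 6.3.** *The rigid simple Lie algebras in characteristic $p>3$ are precisely:*

- *the classical algebras;*
- *the algebras of Theorem 6.1;*
- *the two algebras of Theorem 6.2 given by $\lambda=(1)$ and $\lambda=(0,1)$.*

*Among the graded simple algebras of Cartan or Melikian type, the rigid ones are the restricted Witt and contact algebras, the algebra $H(2;(1,2))^{(2)}$, and the algebras $M(n_1,n_2)$ with $|n_1-n_2|\le1$.*

**Proof.** An open orbit is dense in a component. Conversely, by Theorem 5.1 a dense orbit of a component meets no other component, so it is open. Theorems 6.1 and 6.2 give the list. The graded members are read off from it by (C) and (D). ∎
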